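\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dv}{\operatorname{Div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\err}{\operatorname{err}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Multi-dimensional scalar conservation laws: compactness and regularity from finitely many entropies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In one space dimension, Tartar's method derives strong compactness from two balance laws. In higher dimension, the known substitutes require infinitely many entropies. We prove that finitely many are enough, in every dimension and for every smooth flux that satisfies the non-degeneracy condition of Lions, Perthame and Tadmor. There is an integer $K$ such that the productions of $u,u^2,\ldots,u^K$ control the oscillations of a bounded function $u$. If they are compact in a negative Sobolev space, we obtain strong compactness. If they are measures, then $u$ has Besov regularity and the production of every smooth entropy is a measure. If they vanish, all the productions vanish.

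With two independent variables we obtain the optimal statement: two balance laws give the regularity $B^{1/3}_{3,\infty}$. Hence one entropy controls all the others for the Burgers equation, and so do the two Jin--Kohn entropies for the eikonal equation.
\end{abstract}

\paragraph{Notations.} The space-time variable is $x=(t,y)\in\R^d$, $d=1+n$, and $\Omega\subset\R^d$ is open. We write $B_r=B(0,r)$. If $E$ is an ellipsoid, $\lambda E$ is its dilate about its centre. The \emph{density} of a set $A$ in $E$ is $|A\cap E|/|E|$. The mean of $u$ over a ball $B$ is $u_B$, and $\osc(u;B)$ is the mean of $|u-u_B|$ over $B$. The operator $\Dv$ acts on matrices row by row. For a distribution $g$, we set
$$\|g\|_{-1,B}=\inf\{\|e\|_{L^1(B)}\,:\,g=\dv e\hbox{ in }B\}.$$
A bounded function belongs to $B^{1/p}_{p,\infty,{\rm loc}}$ if $\int_{\Omega'}|u(x+h)-u(x)|^pdx=O(|h|)$ for every $\Omega'\Subset\Omega$. The positive constants $c,C$ may change from line to line.

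\section{Introduction}

We write the scalar conservation law $\partial_tu+\dv_yf(u)=0$ in the form
\begin{equation}\label{eq:cl}
\dv F(u)=0,\qquad F(s)=(s,f(s)),
\end{equation}
where $F$ is smooth over a compact interval $I$ that contains the values of $u$. To an entropy $\eta$ corresponds the field $Q_\eta$ defined by $Q_\eta'=\eta'F'$. The distribution $\dv Q_\eta(u)$ is the \emph{production} of $\eta$. We assume that for some integer $m$,
\begin{equation}\label{eq:nd}
F'(s),\ldots,F^{(m)}(s)\quad\hbox{span }\R^d,\qquad\forall s\in I.
\end{equation}
For smooth fluxes, this is equivalent to the quantitative non-degeneracy condition of Lions, Perthame \& Tadmor \cite{LPT}; see \cite[Section 2.3]{Sil}. The model is the multi-d Burgers flux $F(s)=(s,s^2/2,\ldots,s^d/d)$. We ask how many productions must be controlled in order to prevent $u$ from oscillating.

\bigskip

When $n=1$, two of them are enough for compactness. The argument of L. Tartar \cite{Tar} applies the div-curl lemma to the rows of
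$$M(u)=\int_0^uF'(s)\otimes F'(s)\,ds.$$
For a convex flux, F. Golse \cite{Gol} made it quantitative, and obtained the regularity $B^{1/4}_{4,\infty}$ when $\Dv M(u)$ is a measure. The optimal space $B^{1/3}_{3,\infty}$ was reached later \cite{GoPe,GJO}, but with the help of all the entropies.

When $n\ge2$, compactness and regularity are obtained from velocity averaging \cite{LPT} or from H-measures \cite{Pan}. Both methods need the whole one-parameter family of Kruzhkov's entropies. I know of two results that use a finite family. For $n=2$, Tadmor, Rascle \& Bagnerini \cite{TRB} derive compactness from the rows of $M$, under an additional assumption of regularity in time. In every dimension, D. Serre \cite{Ser} applies Compensated Integrability to $M(u)$ and gets dispersive estimates; see also \cite{SeSi}. This is a gain of integrability, which leaves open the extension of the theorems of Tartar and Golse.

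\bigskip

We prove here that both theorems have a counterpart in every dimension, for the $K\times d$ tensor
$$M_K(u)=\int^u(1,s,\ldots,s^{K-1})\otimes F'(s)\,ds$$
with $K$ large enough. Its rows correspond to the entropies $u^j/j$, $1\le j\le K$. For the Burgers flux, $M_d$ is the tensor of \cite{Ser}.

Let us explain the difficulty. By the Weierstrass theorem and velocity averaging, finitely many polynomial entropies exclude oscillations whose amplitude is comparable to the range of $u$. One would like to rescale and repeat. But this first step gives no pointwise bound. After rescaling, $u$ takes large values on small sets, and the polynomials are huge there. Our remedy is to look at the \emph{largest} oscillation that the entropy productions do not account for. Its maximality yields an inequality of John--Nirenberg type \cite{JN}, so that the rescaled function has almost exponential tails. Such a decay is just sufficient for the polynomials to be dense, and the required degree does not depend on the scale.

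\paragraph{Outline of the article.} The results are stated in Section \ref{s:res}. The central oscillation estimate is proved in Section \ref{s:est}, and its consequences in Section \ref{s:cons}. Section \ref{s:two}, which can be read independently, treats the case of two variables.

\section{Finitely many entropies suffice}\label{s:res}

\begin{thm}[Arbitrary dimension]\label{th:main}
Assume (\ref{eq:nd}). There exist an integer $K$ and positive constants $p,\alpha,b,C$, depending only on $F$ and $I$, such that the following holds for measurable functions $u,u_k:\Omega\to I$.
\begin{enumerate}
\item For every ball $B(x,R)\subset\Omega$ and every $\rho\in(0,1]$,
\begin{equation}\label{eq:fund}
\osc(u;B(x,\rho R))\le C\rho^\alpha+C\rho^{-b}R^{-d}\,\|\Dv M_K(u)\|_{-1,B(x,R)}.
\end{equation}
\item If the sequence $\Dv M_K(u_k)$ is precompact for $\|\cdot\|_{-1,B}$ on every ball $B\Subset\Omega$, then $(u_k)$ is precompact in $L^1_{\rm loc}(\Omega)$.
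\item If $\Dv M_K(u)$ is a locally finite measure, then $u\in B^{1/p}_{p,\infty,{\rm loc}}(\Omega)$, and $\dv Q_\eta(u)$ is a locally finite measure for every $\eta\in C^{K+1}(I)$.
\item If $\Dv M_K(u)=0$, then $u$ is locally H\"older continuous, and $\dv Q_\eta(u)=0$ for every Lipschitz function $\eta$. In particular $u$ is an entropy solution of (\ref{eq:cl}).
\end{enumerate}
\end{thm}

\paragraph{Comments.}
\begin{itemize}
\item The assumption of the second point contains the usual one of compensated compactness: a sequence precompact in $H^{-1}_{\rm loc}$, plus a locally bounded sequence of measures. No regularity in time is required.
\item The measures may have either sign. The third point applies in particular to the weak solutions that satisfy $K-1$ entropy inequalities, for convex polynomials of degrees $2,\ldots,K$. These need not be entropy solutions.
\item For the Burgers flux, $K$ and $p$ depend only on $n$, because an affine change of $s$ is compensated by a linear change of $x$.
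\item At least $d$ entropies, counting $u$ itself, are necessary, however they are chosen. With fewer, any two states $u_\pm$ admit a vector $\xi\ne0$ orthogonal to all the jumps $Q_\eta(u_+)-Q_\eta(u_-)$. Then every function of $\xi\cdot x$ with values in $\{u_-,u_+\}$ has zero productions.
\item Our proof gives no explicit value of $K$ or $p$. I do not know whether $K=d$ is sufficient when $d\ge3$.
\end{itemize}

\subsection{The optimal result in two variables}

When $d=2$, we reach both the minimal number of entropies and the best exponent. Let $\mathbb I$ be a compact interval or the circle $\R/2\pi\mathbb Z$, with distance denoted $|s-s'|$. Let $\Gamma:\mathbb I\to\R^{2\times2}$ satisfy
\begin{equation}\label{eq:curve}
\Gamma'=\psi\otimes a,\qquad\det(\Gamma(s)-\Gamma(s'))\ge c\,|s-s'|^4,
\end{equation}
where $\psi,a:\mathbb I\to\R^2$ are smooth.

\begin{thm}\label{th:two}
Let $\Omega\subset\R^2$ and let $u:\Omega\to\mathbb I$ be measurable. If $\Dv\Gamma(u)$ is a locally finite measure, then $u\in B^{1/3}_{3,\infty,{\rm loc}}(\Omega)$.
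\end{thm}

A single shock shows that the exponent $\frac13$ cannot be improved.

\begin{cor}\label{c:two}
\begin{enumerate}
\item Let $n=1$, and let $f,\bar\eta$ be smooth with $f''>0$ and $\bar\eta''>0$. Let $u$ be a bounded weak solution of (\ref{eq:cl}). If the production of $\bar\eta$ is a locally finite signed measure, then $u\in B^{1/3}_{3,\infty,{\rm loc}}$, and the production of every $C^2$ entropy is a locally finite measure.
\item Let ${\bf m}=(\cos u,\sin u)$ satisfy $\dv{\bf m}=0$ in $\Omega\subset\R^2$. Let $\Sigma_1,\Sigma_2$ be the entropies of Jin \& Kohn \cite{JK}, normalized by
$$\Sigma_1'(s)=\cos 2s\,(-\sin s,\cos s),\qquad\Sigma_2'(s)=\sin 2s\,(-\sin s,\cos s).$$
If $\dv\Sigma_1(u)$ and $\dv\Sigma_2(u)$ are locally finite measures, then ${\bf m}\in B^{1/3}_{3,\infty,{\rm loc}}$, and the production of every smooth entropy of the eikonal equation is a locally finite measure.
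\end{enumerate}
\end{cor}

The first point is known when the production is non-positive \cite{Pan1,DOW}. For signed measures, Lamy \& Otto \cite{LO} studied the Lebesgue points of $u$. The second point says that two classes proposed for the limit of the Aviles--Giga functional coincide locally: that of \cite{ADM}, defined with two entropies, and that of \cite{DO}, defined with all of them. The case of vanishing productions is due to Lorent \& Peng \cite{LP}; the equation $\Dv\Gamma(u)=0$ under (\ref{eq:curve}) is studied in \cite{LLP}. To my knowledge, the case of measures was open.

\section{Proof of Estimate (\protect\ref{eq:fund})}\label{s:est}

After affine changes of $s$ and $x$, we may assume that $I=[0,1]$ and $B(x,R)=B_1$. The constants in this section depend only on $F$.

\subsection{Adapted ellipsoids}

For an interval $J=[v,v+\delta]\subset I$, we define
$$S_J=\left(\frac1\delta\int_JF'\otimes F'\,ds\right)^{1/2},\qquad a_J(\sigma)=S_J^{-1}F'(v+\delta\sigma).$$
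Because of (\ref{eq:nd}), the zeros of $\xi\cdot F'$ are isolated when $\xi\ne0$, and $S_J$ is invertible. A \emph{$J$-ellipsoid} is a set $E=x+rS_JB_1$. We associate with it the rescaled function
\begin{equation}\label{eq:U}
U(z)=\frac{u(x+rS_Jz)-v}\delta\,.
\end{equation}
This is a coordinate-free version of the scaling used in \cite{Sil,Ser}.

\begin{lem}\label{l:geo}
There is $C_0\ge1$ such that $|a_J(\sigma)|\le C_0(1+|\sigma|)^m$ whenever $v+\delta\sigma\in I$. The family $(a_J)$ is precompact in $C([0,1])$. Every $a$ in its closure satisfies $\omega\cdot a\ne0$ a.e., for every unit vector $\omega$.
\end{lem}

\begin{proof}
For $\delta$ bounded below, this follows from the continuity in $J$. Suppose $\delta$ small. We have $\omega\cdot a_J=g/\|g\|$, where $g(\sigma)=\xi\cdot F'(v+\delta\sigma)$ for some unit vector $\xi$, and the norm is that of $L^2(0,1)$. Let $P$ be the Taylor polynomial of $g$ of degree $m-1$ at $0$. By (\ref{eq:nd}), $\|P\|\ge c\delta^{m-1}$, whence $|g-P|\le C\delta\|P\|\,|\sigma|^m$. This gives the bound. It shows also that, as $\delta\to0$, a subsequence of $\omega\cdot a_J$ converges uniformly to a polynomial of unit norm.
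\end{proof}

Since $|S_J^{-1}S_{J'}|^2$ is at most the mean of $|S_J^{-1}F'|^2$ over $J'$, we infer
\begin{equation}\label{eq:dist}
|S_J^{-1}S_{J'}|\le C_0(1+\lambda)^m\qquad\hbox{if}\quad{\rm diam}(J\cup J')\le\lambda|J|.
\end{equation}
Besides $|S_J|\le C$, and the choice $J'=I$ gives $|S_J^{-1}|\le C|J|^{-m}$. Let $b_d$ be the overlap constant in the Besicovitch covering theorem. We fix
$$C_1=4^mC_0,\qquad\theta=(2C_1^2)^{-d},\qquad\tau=\frac\theta{4b_d}\,,\qquad\kappa=2^{-d}\theta\tau.$$

Let $J=[v,w]$. We say that a $J$-ellipsoid is \emph{split} if both $\{u\le v\}$ and $\{u\ge w\}$ have density $>\kappa$ in it. It is \emph{balanced} if both $\{u\le w\}$ and $\{u\ge v\}$ have density $>\kappa$ in it. A split ellipsoid is balanced.

\subsection{A split ellipsoid produces entropy}

The next lemma combines a Liouville theorem with the classical proof of velocity averaging. It involves the truncated powers $\psi_l(\sigma)=\sigma^l{\bf 1}_{(0,1)}(\sigma)$.

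\begin{lem}\label{l:av}
There is an integer $N$ with the following property. If $E$ is a split $J$-ellipsoid for a function $u:NE\to I$, then
$$\max_{0\le l\le N}\left\|\dv\int_0^U\psi_l\,a_J\,d\sigma\right\|_{-1,B_N}\ge\frac1N\,.$$
\end{lem}

\begin{proof}
Otherwise there is a counterexample $(J_N,U_N)$ for every $N$. Let $\chi_N(z,\sigma)={\bf 1}_{\sigma<U_N(z)}$, for $\sigma\in(0,1)$. Up to a subsequence, $a_{J_N}\to a$ uniformly, and $\chi_N$ converges weakly to a function $\chi$ on $\R^d\times(0,1)$, non-increasing in $\sigma$. For every polynomial $\psi$ we have
\begin{equation}\label{eq:eN}
\dv\int_0^1\psi\,a\,\chi_N\,d\sigma=\dv e_N,\qquad e_N\to0\hbox{ in }L^1_{\rm loc}.
\end{equation}
Hence $a(\sigma)\cdot\nabla\chi(\cdot,\sigma)=0$ for a.e. $\sigma$.

We claim that $\int_0^1\chi\,d\sigma$ is constant. To see this, we may mollify $\chi$ in $z$. Given $\sigma<\sigma'$, Lemma \ref{l:geo} provides levels $\sigma<\sigma_1<\cdots<\sigma_d<\sigma'$ at which the transport equation holds, and for which the $a(\sigma_i)$ form a basis. We join any $z$ to any $z'$ by moving successively along $a(\sigma_1),\ldots,a(\sigma_d)$. The transport equations and the monotonicity give $\chi(z,\sigma)\ge\chi(z',\sigma')$, and the claim follows.

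We next prove that $\int_0^1\chi_N\,d\sigma$ converges strongly. Let $\zeta$ be a test function, and $V_N=\int_0^1\psi a(\chi_N-\chi)d\sigma$. By (\ref{eq:eN}),
$$\dv(\zeta V_N)-V_N\cdot\nabla\zeta=\dv(\zeta e_N)-e_N\cdot\nabla\zeta.$$
Apply $(1-\Delta)^{-1/2}$. The left-hand side is then bounded in $L^4$. The right-hand side tends to zero in $L^{1,\infty}$, by the Calder\'on--Zygmund theorem. Thus both tend to zero in $L^2$. Since $V_N\cdot\nabla\zeta\to0$ in $H^{-1}$ by Rellich's theorem, we obtain $\dv(\zeta V_N)\to0$ in $H^{-1}$. If $g_N(\xi,\sigma)$ is the Fourier transform in $z$ of $\zeta(\chi_N-\chi)$, this implies
\begin{equation}\label{eq:Four}
\int_{|\xi|\ge1}\left|\int_0^1\psi\,\frac\xi{|\xi|}\cdot a\;g_N\,d\sigma\right|^2d\xi\longrightarrow0.
\end{equation}
Let $\varepsilon>0$. For each unit vector $\omega$, there is a polynomial $\psi$ such that $\|1-\psi\,\omega\cdot a\|_{L^2(0,1)}<\varepsilon$, because $\omega\cdot a\ne0$ a.e. The same $\psi$ works in a neighbourhood of $\omega$. We partition the sphere into finitely many pieces accordingly, and use (\ref{eq:Four}) on each cone. The Cauchy--Schwarz inequality gives
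$$\limsup\int_{|\xi|\ge1}\left|\int_0^1g_N\,d\sigma\right|^2d\xi\le2\varepsilon^2\sup_N\|g_N\|^2_{L^2}.$$
The integral over $|\xi|\le1$ tends to zero by weak convergence. As $\varepsilon$ is arbitrary, $\int_0^1\chi_N\,d\sigma$ converges in $L^2_{\rm loc}$ to a constant. But it takes each of the values $0$ and $1$ on a set of density $>\kappa$ in $B_1$, a contradiction.
\end{proof}

\subsection{Almost exponential tails}

The equation plays no role in this subsection. The first lemma is an argument of John--Nirenberg type, in which the shape of the ellipsoids changes with the level.

\begin{lem}\label{l:JN}
Let $J_k=[v_k,v_{k+1}]$, $k\ge0$, with $J_0\subset I$ and $|J_k|\le|J_{k+1}|\le2|J_k|$. Let $E$ be a $J_0$-ellipsoid in which $\{u\ge v_1\}$ has density $\le\kappa$. Suppose that, for every $k\ge1$ with $J_k\subset I$, the union of the split $J_k$-ellipsoids contained in $E$ has measure $\le\frac12\kappa\theta^k|E|$. Then
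$$|\{u\ge v_{k+1}\}\cap\tfrac12E|\le\kappa\theta^k|E|,\qquad\forall k\ge0.$$
The symmetric statement holds for decreasing levels and sub-level sets.
\end{lem}

\begin{proof}
We use affine coordinates in which $E=B_1$. By (\ref{eq:dist}), the ratio of the extreme axes of a $J_k$-ellipsoid is at most $C_1^{2k}$. Let $A_k=\{u\ge v_k\}$ and $R_k=\frac12+2^{-k}$. We show by induction that
$$|A_k\cap B_{R_k}|\le\kappa\theta^{k-1}|B_1|.$$
This is true for $k=1$. Assume it for $k$. If $J_k\not\subset I$, then $A_{k+1}$ is empty. Otherwise, let $z\in B_{R_{k+1}}$ be a point of density of $A_{k+1}$. The $J_k$-ellipsoid of centre $z$ and largest semi-axis $2^{-k-1}$ lies in $B_{R_k}$, and has volume $\ge2^{-d}\theta^k|B_1|$. The density of $A_{k+1}$ in it is thus at most $2^d\kappa/\theta=\tau$. By shrinking it, we find a $J_k$-ellipsoid $E_z$ of centre $z$ in which this density equals $\tau$.

If $E_z$ is not split, then $\{u\le v_k\}$ has density $\le\kappa\le\frac12$ in it, because $\tau>\kappa$. Hence $|A_{k+1}\cap E_z|\le2\tau|A_k\cap E_z|$. We apply the Besicovitch theorem to these homothetic ellipsoids, and the assumption to the split ones:
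$$|A_{k+1}\cap B_{R_{k+1}}|\le2\tau b_d|A_k\cap B_{R_k}|+\tfrac12\kappa\theta^k|B_1|\le\kappa\theta^k|B_1|.$$
This completes the induction.
\end{proof}

Let $e$ be an integrable function over $B_1$, extended by zero. We set
$$\err(E)=\sup_{\lambda\ge1}\frac1{|\lambda E|}\int_{\lambda E}|e|\,dx.$$
Consider the ellipsoids $E'\subset E$ whose axis ratio is at most $G$ in the coordinates where $E=B_1$, and which satisfy $\err(E')>L\err(E)$. Their union $\cal O$ obeys
\begin{equation}\label{eq:max}
|{\cal O}|\le15^dG^dL^{-1}|E|.
\end{equation}
Indeed, we may assume $G^{-d}L\ge3^d$. In these coordinates, each $E'$ lies in a ball over which the mean of $|e|$ exceeds $G^{-d}L\err(E)$. Such a ball has radius less than $1$, since a ball of radius $r\ge1$ that meets $B_1$ lies in $B_{3r}$. It is thus contained in $B_3$, and (\ref{eq:max}) follows from the Vitali lemma.

We now introduce the weights
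$$w_q(\sigma)=\left(1+\frac{|\sigma|}{2q}\right)^{-q/2},$$
which decrease to $\exp(-|\sigma|/4)$ as $q\to\infty$. The integer $N$ is that of Lemma \ref{l:av}.

\begin{lem}\label{l:tail}
There exist $N'\ge N$, $C_2$ and $q_0$ such that the following holds for every $q\ge q_0$. Let $E$ be a balanced $J$-ellipsoid with $N'E\subset B_1$. Assume that every split $J'$-ellipsoid $E'\subset N'E$ with $|J'|\ge2|J|$ satisfies
\begin{equation}\label{eq:dirty}
\err(E')>\left(|J'|/|J|\right)^q\err(E).
\end{equation}
Then the function (\ref{eq:U}) satisfies
\begin{equation}\label{eq:tail}
|\{z\in B_N\,:\,|U(z)|\ge\sigma\}|\le C_2\,w_q(\sigma),\qquad\forall\sigma\ge0.
\end{equation}
\end{lem}

It is essential that $C_2$ does not depend on $q$.

\begin{proof}
We treat $\{U\ge\sigma\}$, the other side being symmetric. Write $J=[v,v+\delta]$ and $E=x+rS_JB_1$. For an integer $k_0$, let $G=C_0(4k_0+4)^m$ and $N'=2NG^2$. We fix $k_0$ so large that $\theta^{k_0}(N')^d\le1$. With $\Lambda=\theta^{-2}$, we then take $q_0$ such that
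$$\Lambda^{k_0/q_0}\le2,\qquad15^dG^{2d}2^{-q_0}\le\kappa/2.$$

Let $J^*=[v+(4k_0+1)\delta,\,v+(4k_0+3)\delta]$. If $J^*\not\subset I$, then $U\le4k_0+3$ and there is nothing to prove. Otherwise, define $E^*=x+2NGrS_{J^*}B_1$. From (\ref{eq:dist}),
$$2NE\subset E^*\subset N'E,\qquad\err(E^*)\le G^{2d}\err(E).$$
Since $G^{2d}\le2^q$, (\ref{eq:dirty}) shows that $E^*$ is not split.

Starting from $J_0=J^*$, we lay consecutive intervals $J_k$ of lengths $2\delta\Lambda^{k/q}$, either upwards or downwards. A split $J_k$-ellipsoid $E'\subset E^*$ satisfies $\err(E')>2^q\Lambda^kG^{-2d}\err(E^*)$. By (\ref{eq:max}), the union of these has measure at most
$$15^dC_1^{2kd}G^{2d}2^{-q}\Lambda^{-k}|E^*|\le\tfrac12\kappa\theta^k|E^*|,$$
as required in Lemma \ref{l:JN}.

Suppose that $\{u\le\min J^*\}$ has density $\le\kappa$ in $E^*$. We apply Lemma \ref{l:JN} downwards. Since $J_1,\ldots,J_{k_0}$ have lengths $\le4\delta$, we obtain
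$$|\{u\le v+\delta\}\cap E|\le\kappa\theta^{k_0}|E^*|\le\kappa|E|,$$
which is impossible, for $E$ is balanced. As $E^*$ is not split, $\{u\ge\max J^*\}$ must therefore have density $\le\kappa$ in $E^*$. Lemma \ref{l:JN}, applied upwards, gives $|\{U\ge\sigma_k\}\cap B_N|\le C\theta^k$, where
$$\sigma_k=4k_0+1+2\sum_{j=0}^k\Lambda^{j/q}\le4k_0+1+2q\left(\Lambda^{(k+1)/q}-1\right).$$
Given $\sigma\ge0$, let $k\ge-1$ be the largest integer such that $\Lambda^{(k+1)/q}\le1+\sigma/(2q)$. Then $\theta^{k+2}\le w_q(\sigma)$, whence $|\{U\ge4k_0+1+\sigma\}\cap B_N|\le Cw_q(\sigma)$; this is trivial if $k=-1$. Finally $w_q(\sigma)\le Cw_q(\sigma+4k_0+1)$, uniformly in $q$.
\end{proof}

\subsection{The choice of $K$}

Polynomials are dense in the space $L^1(\R)$ with weight $W=(1+|\sigma|)^m\exp(-|\sigma|/4)$. For if a bounded function $g$ annihilates them, the Fourier transform of $gW$ is holomorphic in a strip and flat at the origin, so that $g=0$. We may therefore choose polynomials $P_0,\ldots,P_N$ such that
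\begin{equation}\label{eq:appr}
C_0C_2\int_\R|\psi_l-P_l|\,(1+|\sigma|)^m\,w_q(\sigma)\,d\sigma<\frac1{2N}\,,\qquad0\le l\le N,
\end{equation}
holds for $q=\infty$. We take $K$ larger than their degrees. By dominated convergence, (\ref{eq:appr}) remains true for some finite $q\ge\max(q_0,K+m,4dm+2)$, which we fix.

From now on, $e$ is a matrix field such that $\Dv M_K(u)=\Dv e$ in $B_1$. We say that a $J$-ellipsoid $E$ is \emph{clean} if $\err(E)\le\varepsilon_1|J|^q$.

\begin{lem}\label{l:up}
If the constant $\varepsilon_1>0$ is small enough, the following holds. Let $E$ be a clean split $J$-ellipsoid with $N'E\subset B_1$. Then $N'E$ contains a clean split $J'$-ellipsoid with $|J'|\ge2|J|$.
\end{lem}

\begin{proof}
If not, the assumption of Lemma \ref{l:tail} is met. Fubini's theorem, Lemma \ref{l:geo}, (\ref{eq:tail}) and (\ref{eq:appr}) yield
$$\int_{B_N}\left|\int_0^U(\psi_l-P_l)\,a_J\,d\sigma\right|dz<\frac1{2N}\,.$$
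On the other hand,
$$\int_0^UP_l\,a_J\,d\sigma=\frac1\delta\,S_J^{-1}\int_v^uP_l\left(\frac{s-v}\delta\right)F'(s)\,ds.$$
Up to an additive constant, the last integral is a combination of the rows of $M_K(u)$, with coefficients $O(\delta^{1-K})$. The divergence in $z$ is unchanged if we replace these rows by those of $e$. Consequently
$$\left\|\dv\int_0^UP_l\,a_J\,d\sigma\right\|_{-1,B_N}\le C\delta^{-K-m}\err(E)\le C\varepsilon_1.$$
When $C\varepsilon_1\le\frac1{2N}$, this contradicts Lemma \ref{l:av}.
\end{proof}

\subsection{End of the proof}

Let $\delta\in(0,\frac12]$, $\lambda=N'+1$, $\gamma=\log_2\lambda$ and $R_\delta=\delta^\gamma/\lambda$. We claim that $B_{R_\delta}$ contains no clean split $J$-ellipsoid with $|J|\ge\delta$. Suppose indeed that $E_j\subset B_{\lambda^jR_\delta}$ is clean and split, for an interval of length $\ge2^j\delta$. Then $2^j\delta\le1$, whence $N'E_j\subset B_{\lambda^{j+1}R_\delta}\subset B_1$, and Lemma \ref{l:up} produces $E_{j+1}$. The existence of $E_0$ would thus imply $2^j\delta\le1$ for every $j$, which is absurd.

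For $v\in[0,1-\delta]$, let $E_v=c\delta^\gamma S_{[v,v+\delta]}B_1$, with $c$ so small that $N'E_v\subset B_{R_\delta}$. These ellipsoids contain $B_\rho$, where $\rho=c'\delta^{\gamma+m}$, and $|E_v|\le C\delta^{-dm}|B_\rho|$. Consider the set of $v$ for which $\{u\ge v\}$ has density $\ge\frac12$ in $E_v$, and the set of $v$ for which $\{u\le v+\delta\}$ has. They are closed and cover $[0,1-\delta]$. The first contains $0$ and the second contains $1-\delta$. They have therefore a common point $v$, for which $E_v$ is balanced.

If $\|e\|_{L^1}\le\varepsilon_1\delta^q|B_\rho|$, then $E_v$ is clean. Thanks to the claim, Lemma \ref{l:tail} applies to it. Since $q/2>2dm$, we obtain
$$\frac1{|B_\rho|}\int_{B_\rho}|u-v|^{2dm}dx\le\frac{C\delta^{-dm}}{|E_v|}\int_{E_v}|u-v|^{2dm}dx\le C\delta^{dm},$$
whence $\osc(u;B_\rho)\le C\sqrt\delta$. In the opposite case, we use $\osc(u;B_\rho)\le1$. Either way,
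$$\osc(u;B_\rho)\le C\sqrt\delta+C\delta^{-q}\rho^{-d}\|e\|_{L^1}.$$
Taking the infimum over $e$, we get (\ref{eq:fund}) for small $\rho$, with $\alpha=\frac1{2(\gamma+m)}$ and $b=d+\frac q{\gamma+m}$. The other values of $\rho$ are covered by increasing $C$. The estimate remains true if we increase $K$.

\section{Proof of Theorem \protect\ref{th:main}}\label{s:cons}

The remaining statements are local. We shall use that a measure $\mu$ satisfies
\begin{equation}\label{eq:newt}
\|\mu\|_{-1,B(x,R)}\le CR\,|\mu|(B(x,R)),
\end{equation}
as one sees by taking for $e$ the gradient of its Newtonian potential.

\subsection{Compactness}

Let $B'\Subset B\Subset\Omega$ be balls and $\varepsilon>0$. Test functions are dense in $L^1(B)$, and the sequence is totally bounded. We may thus write $\Dv M_K(u_k)=\Dv e_k+g_k$ in $B$, where $\|e_k\|_{L^1}\le\varepsilon$ and $|g_k|\le C_\varepsilon$. We integrate (\ref{eq:fund}) with respect to the centre, for small $R$:
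$$\int_{B'}\osc(u_k;B(x,\rho R))\,dx\le C\rho^\alpha+C\rho^{-b}(\varepsilon+C_\varepsilon R).$$
Choosing successively $\rho$, $\varepsilon$ and $R$, we make the right-hand side arbitrarily small, uniformly in $k$. Let $\omega$ be the normalized indicator function of $B_{\rho R}$. Away from the boundary of $B'$, the left-hand side dominates the $L^1$-norm of $u_k-u_k*\omega*\omega$. Since the sequence $u_k*\omega*\omega$ is precompact, the second point is proved.

\subsection{Regularity}

Let $\mu=\Dv M_K(u)$, which we may assume to be finite. Let $\lambda=1+{\cal M}|\mu|$, where $\cal M$ is the Hardy--Littlewood maximal operator. With $r=\rho R$, (\ref{eq:fund}) and (\ref{eq:newt}) give
$$\osc(u;B(x,r))\le C\rho^\alpha+C\rho^{-b-1}r\lambda(x).$$
When $r\lambda(x)\le1$ we take $\rho=(r\lambda(x))^{1/(\alpha+b+1)}$, for which $R\le\sqrt r$. Hence, for $x\in\Omega'\Subset\Omega$ and $r$ small,
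$$\osc(u;B(x,r))\le C(r\lambda(x))^\beta,\qquad\beta=\frac\alpha{\alpha+b+1}\,.$$
This is obvious when $r\lambda(x)>1$. Summing over dyadic radii, we find that nearby Lebesgue points satisfy
\begin{equation}\label{eq:point}
|u(x)-u(x')|\le C|x-x'|^\beta\,(\lambda(x)+\lambda(x'))^\beta.
\end{equation}
If $\mu=0$, this says that $u\in C^\beta_{\rm loc}$. In general, the weak type inequality for $\cal M$ yields
$$|\{x\in\Omega'\,:\,|u(x+h)-u(x)|>\sigma\}|\le C|h|\,\sigma^{-1/\beta}.$$
Since $u$ is bounded, $u\in B^{1/p}_{p,\infty,{\rm loc}}$ for $p=1+1/\beta$.

\subsection{The other entropies}

The exponents $\beta$ and $p$ being fixed, we increase $K$ so that $K\ge p$. Let $(\phi_i)$ be a partition of unity subordinate to balls $B^i$ of radius $r$ with bounded overlap, with $|\nabla\phi_i|\le C/r$. Let $v_i$ be the mean of $u$ over $B^i$. We write $\eta=T_i+\eta_i$, where $T_i$ is the Taylor polynomial of degree $K$ at $v_i$. We normalize $Q_{\eta_i}$ so that $|Q_{\eta_i}(s)|\le C|s-v_i|^{K+1}$. The production of $T_i$ is a combination of the components of $\mu$, with bounded coefficients. Thus, for a test function $\phi$ supported in $\Omega'$,
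$$|\langle\dv Q_\eta(u),\phi\rangle|\le C\int|\phi|\,d|\mu|+C\left(\frac{\|\phi\|_\infty}r+\|\nabla\phi\|_\infty\right)\sum_i\int_{B^i}|u-v_i|^{K+1}dx,$$
where the sum runs over the balls that meet $\Omega'$. This sum is $O(r)$, by the Besov estimate. Letting $r\to0$, we see that $\dv Q_\eta(u)$ is a measure.

If $\mu=0$, the sum is $O(r^{(K+1)\beta})=o(r)$, and $\dv Q_\eta(u)=0$. This extends to Lipschitz entropies by approximation. Theorem \ref{th:main} is proved.

\section{The case of two variables}\label{s:two}

We prove Theorem \ref{th:two} by an iteration of Campanato type, an approach used in \cite{LO} for Lebesgue points. The gain from $\frac14$ to $\frac13$ comes from measuring the oscillation on ellipses whose shape depends on the oscillation itself, as in DiBenedetto's intrinsic scaling for degenerate parabolic equations.

We may assume that $\Omega$ is bounded and that $\mu=\Dv\Gamma(u)$ is finite. We fix $\Omega''\Subset\Omega'\Subset\Omega$.

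\subsection{Golse's estimate and the rescaling}

We need the estimate of \cite{Gol} in the case where neither row is divergence-free:
\begin{equation}\label{eq:Gol}
\int_{\Omega'\cap(\Omega-\ell)}|u(x+\ell)-u(x)|^4dx\le C|\ell|,\qquad\forall\ell\in\R^2.
\end{equation}
For smooth compactly supported fields $X,Y$, the Helmholtz decomposition gives
$$\int\det(X,Y)\,dx=\int(\phi_X\dv Y-\phi_Y\dv X)\,dx,\qquad\phi_X=\Delta^{-1}{\rm curl}\,X.$$
Let $\zeta$ be a cut-off function equal to $1$ on $\Omega'$. We apply the identity to the $\ell$-increments of the mollified rows of $\zeta\Gamma(u)$, and move both increments onto the potentials. The second difference of the kernel $x/|x|^2$ has $L^1$-norm $C|\ell|$. The rows are bounded and their divergences are finite measures, so the integral is $O(|\ell|)$. With (\ref{eq:curve}), this proves (\ref{eq:Gol}).

\bigskip

Let $P_v$ be the matrix with columns $\psi(v),\psi'(v)$, and $L_v$ that with columns $a(v),a'(v)$. Letting $s,s'\to v$ in (\ref{eq:curve}), we find $\det P_v\det L_v>0$. For $0<\delta\le1$, we set $D_\delta={\rm diag}(1,\delta)$ and
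$$E(x,v,\delta,h)=x+\frac h\delta\,L_vD_\delta B_1.$$
This ellipse has length of order $h/\delta$ along $a(v)$, width of order $h$, and area of order $h^2/\delta$. It shrinks when $\delta$ increases. For $\Lambda\ge1$,
\begin{equation}\label{eq:incl}
E(x,v',\delta',h)\subset C\Lambda\,E(x,v,\delta,h)\qquad\hbox{if}\quad\delta\le\Lambda\delta',\quad|v-v'|\le\Lambda\delta'.
\end{equation}
On $E=E(x,v,\delta,h)$ we use the unknown $U(z)=\delta^{-1}(u(x+\frac h\delta L_vD_\delta z)-v)$, where $u-v$ is taken in $(-\pi,\pi]$ in the case of the circle. The rescaled curve is
$$\hat\Gamma(\sigma)=\delta^{-1}(P_vD_\delta)^{-1}\left(\Gamma(v+\delta\sigma)-\Gamma(v)\right)(L_vD_\delta)^{-T}.$$
On the range of $U$ it satisfies $|\hat\Gamma_{ij}(\sigma)|\le C|\sigma|^{i+j-1}$ and $\det\hat\Gamma(\sigma)\ge c\sigma^4$. As $\delta\to0$, it converges locally uniformly to Tartar's tensor
$$M(\sigma)=\begin{pmatrix}\sigma&\sigma^2/2\\ \sigma^2/2&\sigma^3/3\end{pmatrix}.$$
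The mass of $\Dv\hat\Gamma(U)$ in $B_1$ is at most $C|\mu|(E)/(h\delta^2)$.

\begin{lem}\label{l:lim}
Consider a sequence of ellipses $E_k\subset\Omega$ such that $\delta_k\to0$, $|\mu|(E_k)=o(h_k\delta_k^2)$ and $\|U_k\|_{L^4(B_1)}\le C_3$. Then a subsequence of $U_k$ converges in $L^4_{\rm loc}(B_1)$ to a locally Lipschitz solution of $\partial_1U+U\partial_2U=0$. On $B_{1/2}$, $|U|+|\nabla U|$ is bounded in terms of $C_3$ only.
\end{lem}

\begin{proof}
Let $X_k,Y_k$ be the rows of $\hat\Gamma_k(U_k)$. They are bounded in $L^4\times L^2$ and in $L^2\times L^{4/3}$, respectively. Let us fix $\rho<1$.

We first make $X_k$ divergence-free in $B_\rho$. We drop the index and work in the original variables, dilated so that $h=1$. The first row $V$ of $P_v^{-1}(\Gamma(u)-\Gamma(v))$ is bounded, and $|\dv V|(E)\le\delta^2$. Let $\zeta$ be supported in $E$, equal to $1$ on $\rho E$, with $|\nabla\zeta|\le C$. We set
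$$Z=\nabla\Delta^{-1}(\zeta\dv V)=\nabla\Delta^{-1}\dv(\zeta V)-\nabla\Delta^{-1}(V\cdot\nabla\zeta).$$
The first expression gives $|\{|Z|>\sigma\}|\le C\delta^4\sigma^{-2}$. The second gives $\|Z\|_{L^{40}(E)}\le C\delta^{-1/40}|\log\delta|$, by the Calder\'on--Zygmund theorem and the bound $\sup_x\int_E|x-x'|^{-1}dx'\le C|\log\delta|$. We use $|E|\le C/\delta$ where $|Z|\le\delta^3$, the first estimate where $\delta^3<|Z|\le\delta^{-1/4}$, and the second one elsewhere. The result is
$$\int_E(|Z|^2+|Z|^4)\,dx\le C\delta^{7/2}.$$
The rescaled field $\hat Z=\delta^{-1}(L_vD_\delta)^{-1}Z$ therefore satisfies $\int_{B_1}(|\hat Z_1|^4+|\hat Z_2|^2)dz\le C\delta^{1/2}$. Thus, in $B_\rho$,
$$X_k=(\partial_2\phi_k,-\partial_1\phi_k)+o(1)\qquad\hbox{in }L^4\times L^2,$$
for some $\phi_k$ of zero mean. By the Poincar\'e inequality, the mean oscillation of $\phi_k$ over rectangles of sides $r^{5/3}\times r$ is $O(r^{1/3})$. The $\phi_k$ are thus locally equicontinuous.

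We extract a subsequence such that $\phi_k\to\phi$ locally uniformly and $U_k$ generates a Young measure $\nu_z$. The weak limits $X,Y$ of $X_k,Y_k$ are the rows of $\langle\nu,M\rangle$, and $\dv Y=0$. In the sense of distributions,
$$\det\hat\Gamma_k(U_k)=\dv(\phi_kY_k)-\phi_k\dv Y_k+o(1)\longrightarrow\dv(\phi Y)=\det\langle\nu,M\rangle.$$
The product rules are justified by mollifying $\phi_k$ and $\phi$. The left-hand side being non-negative, its limit is at least $\langle\nu,\det M\rangle$. But
$$\langle\nu,\det M\rangle-\det\langle\nu,M\rangle=\frac1{24}\iint(\sigma-\sigma')^4d\nu(\sigma)\,d\nu(\sigma').$$
Hence $\nu_z$ is a Dirac mass at some $U(z)$, and $\det\hat\Gamma_k(U_k)$ converges in $L^1_{\rm loc}$, by Scheff\'e's lemma. Since it dominates $cU_k^4$, and $\rho$ is arbitrary, $U_k\to U$ in $L^4_{\rm loc}(B_1)$. Moreover $\Dv M(U)=0$.

We now invoke the theorem of De Lellis, Otto \& Westdickenberg \cite{DOW}: a weak solution of the Burgers equation of class $L^4_{\rm loc}$ in an open set, which satisfies the inequality for the entropy $U^2/2$, is locally bounded and is an entropy solution. It applies to $U(z)$ and to $U(-z)$. Oleinik's inequality thus holds in both directions, and $U$ is locally Lipschitz. Its characteristics are chords of $B_1$ that do not cross, so that $\arctan U$ is Lipschitz on $B_{3/4}$ with a universal constant. If $|U|$ takes a large value $\Lambda$ in $B_{1/2}$, it follows that $|U|\ge c\Lambda$ on a disc of radius $c/\Lambda$, whence $\Lambda^2\le CC_3^4$. This bounds $U$, and then $\nabla U$.
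\end{proof}

\subsection{The local amplitude}

Let us define
$${\cal D}(x,v,\delta,h)=\sup_{\lambda\ge1}\,\frac1{\lambda^8\delta^3h^2}\int_{\Omega\cap\lambda E(x,v,\delta,h)}|u-v|^4dx'.$$
This quantity is lower semi-continuous, and non-increasing in $\delta$. When $\delta=1$ it is bounded by a constant $A>0$ that depends only on $\Gamma$. For small $h$, the \emph{local amplitude} $\delta_h(x)$ is the least $\delta\in[h^{1/3},1]$ such that ${\cal D}(x,v,\delta,h)\le A$ for some $v$. We select such a $v=v_h(x)$ measurably, and denote by $E_h(x)$ the corresponding ellipse. Its diameter is $O(h^{2/3})$. Near $\Omega'$, its bounded dilates are thus contained in $\Omega$.

We have, for $\Lambda\ge1$,
\begin{equation}\label{eq:slow}
\delta_{h'}(x')\le C(\Lambda)\,\delta_h(x)\qquad\hbox{if}\quad x'\in\Lambda E_h(x),\quad h/\Lambda\le h'\le h.
\end{equation}
Indeed, write $(v,\delta)=(v_h,\delta_h)(x)$. If $\delta\le\delta'\le1$, then $\lambda E(x',v,\delta',h')\subset2\Lambda\lambda E_h(x)$, so that ${\cal D}(x',v,\delta',h')\le2^8\Lambda^{10}(\delta/\delta')^3A$.

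\begin{lem}\label{l:sym}
Let $h$ be small, $x\in\Omega'$ and $x'\in E_h(x)$. Then $x\in CE_h(x')$ and $C^{-1}\le\delta_h(x')/\delta_h(x)\le C$.
\end{lem}

\begin{proof}
Let $(v,\delta)$ and $(v',\delta')$ be the parameters at $x$ and $x'$. We know that $\delta'\le C\delta$. Let $\delta''=\min(1,\max(\delta,\delta',|v-v'|))$. By (\ref{eq:incl}), the ellipse $E(x',v,\delta'',h)$ lies in both $2E_h(x)$ and $CE_h(x')$. Integrating $|v-v'|^4\le8|u-v|^4+8|u-v'|^4$ over it, we get $|v-v'|^4\le C\delta''\delta^3$, whence $|v-v'|\le C\delta$. Then (\ref{eq:incl}) gives $x\in CE_h(x')$, and (\ref{eq:slow}) gives $\delta\le C\delta'$.
\end{proof}

\begin{lem}\label{l:impr}
There exist $\vartheta\in(0,\frac14]$ and $\varepsilon\in(0,1)$ with the following property. Suppose that $E=E(x,v,\delta,h)\subset\Omega$ and
$${\cal D}(x,v,\delta,h)\le A,\qquad\delta\le\varepsilon,\qquad|\mu|(E)\le\varepsilon h\delta^2.$$
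Then ${\cal D}(x,v',\sqrt\vartheta\,\delta,\vartheta h)\le A$ for some $v'$.
\end{lem}

\begin{proof}
Fix $\vartheta$, and suppose that no $\varepsilon$ works. Lemma \ref{l:lim} applies to a sequence of counterexamples, whose index we omit. The constants below do not depend on $\vartheta$. We choose $v'\in\mathbb I$ such that $(v'-v)/\delta\to U(0)$, and put $E'=E(x,v',\sqrt\vartheta\,\delta,\vartheta h)$. By (\ref{eq:incl}), $\lambda E'\subset\lambda'E$ with $\lambda'=C\lambda\sqrt\vartheta$. We must estimate
$$T_\lambda=\frac1{\lambda^8\vartheta^{7/2}\delta^3h^2}\int_{\Omega\cap\lambda E'}|u-v'|^4dx'.$$
If $\lambda'>\frac12$, the integral is at most $C(\lambda')^8\delta^3h^2$, whence $T_\lambda\le C\sqrt\vartheta$.

If $\lambda'\le\frac12$, we pass to the variable $z$. The image of $\lambda E'$ converges to the set of points $\lambda\sqrt\vartheta\,z_1(1,U(0))+\lambda\vartheta z_2(0,1)$, $|z|<1$, whose area is $\pi\lambda^2\vartheta^{3/2}$. There $|U-U(0)|\le C\lambda\vartheta$, because $U$ is Lipschitz and is constant along the characteristic through the origin. The convergence in $L^4$ gives $T_\lambda\le C\vartheta^2+o(1)$, uniformly in these $\lambda$.

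We reach a contradiction as soon as $C\sqrt\vartheta<A$.
\end{proof}

\subsection{Proof of Theorem \protect\ref{th:two}}

For $x\in\Omega'$ and $h$ small, we claim that
\begin{equation}\label{eq:iter}
\delta_{\vartheta h}(x)^3\le\vartheta^{3/2}\delta_h(x)^3+h+{\bf 1}_{\delta_h(x)>\varepsilon}+Ch\,\frac{|\mu|(E_h(x))}{|E_h(x)|}\,.
\end{equation}
If Lemma \ref{l:impr} applies to $E_h(x)$, the first two terms suffice. If $\delta_h(x)>\varepsilon$, the third one does. Otherwise $|\mu|(E_h(x))>\varepsilon h\delta_h(x)^2$, and the last term suffices, by (\ref{eq:slow}).

We integrate (\ref{eq:iter}) over $\Omega'$. By Fubini's theorem and Lemma \ref{l:sym}, the last term contributes at most $Ch|\mu|(\Omega)$. Where $\delta_h(x)>\varepsilon$, we have ${\cal D}(x,u(x),\varepsilon,h)>A$. Bounding the supremum over $\lambda$ by a dyadic sum, and using (\ref{eq:Gol}), we obtain
$$|\{\delta_h>\varepsilon\}\cap\Omega'|\le\frac1A\int_{\Omega'}{\cal D}(x,u(x),\varepsilon,h)\,dx\le C\sum_{j\ge0}2^{-8j}h^{-2}(2^jh)^3\le Ch.$$
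The quantity $H(h)=h^{-1}\int_{\Omega'}\delta_h^3\,dx$ satisfies therefore $H(\vartheta h)\le\frac12H(h)+C$. It is bounded along a sequence $h=\vartheta^jh_0$.

Given a small vector $\ell$, take $h$ in this sequence with $\vartheta h<|\ell|\le h$. With the constant of Lemma \ref{l:sym}, the definition of $\delta_h$ and the H\"older inequality give
$$\frac1{|E_h(x)|}\int_{CE_h(x)}|u(x'+\ell)-u(x')|^3dx'\le C'\delta_h(x)^3.$$
We integrate over $x\in\Omega'$. By Lemma \ref{l:sym}, a point $x'\in\Omega''$ belongs to $CE_h(x)$ for every $x\in E_h(x')$, and the two ellipses have comparable areas. Hence
$$\int_{\Omega''}|u(x'+\ell)-u(x')|^3dx'\le ChH(h)\le C|\ell|,$$
which is the theorem.

\subsection{Proof of Corollary \protect\ref{c:two}}

For the first point, we take $\psi=(1,\bar\eta')$ and $a=(1,f')$. Condition (\ref{eq:curve}) follows from
$$\det(\Gamma(s)-\Gamma(s'))=\frac12\int_{s'}^s\!\int_{s'}^s(\bar\eta'(\sigma)-\bar\eta'(\sigma'))(f'(\sigma)-f'(\sigma'))\,d\sigma\,d\sigma'.$$
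Thus $u\in B^{1/3}_{3,\infty,{\rm loc}}$. We conclude with the commutator argument of \cite{CET}. Denoting by a superscript the mollification at scale $h$, we set $r_h=F(u^h)-F(u)^h$. Then
$$\dv Q_\eta(u^h)=\dv(\eta'(u^h)\,r_h)-\eta''(u^h)\,\nabla u^h\cdot r_h.$$
Locally, $\|r_h\|_{L^{3/2}}=O(h^{2/3})$ and $\|\nabla u^h\|_{L^3}=O(h^{-2/3})$. The first term on the right tends to zero, and the second is bounded in $L^1_{\rm loc}$.

For the second point, the matrix $\Gamma$ with rows $\Sigma_1,\Sigma_2$ satisfies, with $\sigma=\frac12(s-s')$,
$$\det(\Gamma(s)-\Gamma(s'))=\sin^2\sigma-\frac19\sin^23\sigma\ge\frac89\sin^4\sigma.$$
Theorem \ref{th:two} gives ${\bf m}\in B^{1/3}_{3,\infty,{\rm loc}}$. Ghiraldin \& Lamy \cite{GL} proved that a divergence-free unit vector field has this regularity if and only if all its smooth entropy productions are locally finite measures. This ends the proof.

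\end{document}
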